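\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{propn}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{The Exponent of Simultaneous Polynomial Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_1,\dots,P_\ell$ be real polynomials of degree at most $k$ that vanish at the origin, and let $\sigma(k,\ell)$ be the best exponent $\sigma$ for which there is always an $n\leq N$ with $\|P_i(n)\|\ll N^{-\sigma}$ for every $i$. The random model predicts that $\sigma(k,\ell)=1/\ell$.

We show that this prediction fails whenever $k,\ell\geq2$. We also prove that $\sigma(k,\ell)\geq 1/(J_k\ell)$, where $J_2=11/3$, $J_3=17/3$ and $J_k=\min\{2^{k-1},k(k-1)\}$ for $k\geq4$. The previous record was $J_k=10.5\,k(k-1)$. In particular
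\[\frac{3}{11\ell}\leq\sigma(2,\ell)\leq\frac1{2\ell-3}\qquad(\ell\geq2).\]
Finally, we extend Heilbronn's theorem to difference sets, and show that in this setting its exponent $1/2$ is best possible.
\end{abstract}
\maketitle

\setlength{\parskip}{4pt}

\section{Introduction.}
\subsection{Background}
Write $\|x\|$ for the distance from $x$ to the nearest integer. By Dirichlet's theorem, for any $\alpha_1,\dots,\alpha_\ell\in\R$ there is an integer $1\leq n\leq N$ with $\|\alpha_in\|\ll N^{-1/\ell}$ for all $i$. Heilbronn \cite{H} proved that one can always achieve $\|\alpha n^2\|\ll N^{-1/2+\eps}$, and Zaharescu \cite{Z} replaced $1/2$ by $4/7$.

In general, let $\sigma(k,\ell)$ be the supremum of those $\sigma$ for which
\begin{equation}\label{problem}
\min_{1\leq n\leq N}\ \max_{1\leq i\leq \ell}\|P_i(n)\|\leq C(k,\ell,\sigma)\,N^{-\sigma}
\end{equation}
holds for all $N$ and all real polynomials $P_i$ with $P_i(0)=0$ and $\deg P_i\leq k$. Define $\sigma^*(k,\ell)$ in the same way, allowing only monomials $P_i(n)=\alpha_in^k$. The problem of determining these exponents is the subject of much of the books \cite{S} and \cite{B86}, and is the question with which \cite{M} opens.

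Random coefficients show that $\sigma(k,\ell)\leq1/\ell$, and $1/\ell$ is the value that the random model predicts, see \cite[Section 1]{Lau}. For $\ell=1$ this prediction is a well-known conjecture \cite{B86}. We know of no earlier upper bound below $1/\ell$.

In the other direction, Schmidt \cite{S} proved that $\sigma^*(2,\ell)\geq1/(\ell^2+\ell)$, and Baker and Harman \cite{BH} that $\sigma(k,\ell)\geq1/(\ell^2+c_k\ell)$. Green and Tao \cite{GT} recast Schmidt's method in terms of theta functions. Lyall and Magyar \cite{LM} extended that version to all degrees, as a tool for simultaneous recurrence in dense sets. The correct order of magnitude in $\ell$ was found by Maynard \cite{M}, whose argument was made explicit and sharpened by Lau \cite{Lau}.

\subsection{Statement of Main Results}
The best result to date for large $\ell$ is the following.

\begin{thm}[Maynard \cite{M}, Lau \cite{Lau}]\label{ML}
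Let $k\geq2$, $J=10.5\,k(k-1)$ and $\eps>0$. If $P_1,\dots,P_\ell\in\R[n]$ have degree at most $k$ and vanish at $0$, and $0<\delta_1,\dots,\delta_\ell\leq1$, then there exists $n\in\N$ with
\begin{equation}\label{volume}
n\leq C(k,\ell,\eps)\,(\delta_1\cdots\delta_\ell)^{-J-\eps}\quad\text{and}\quad\|P_i(n)\|\leq\delta_i\ \ \text{for all}\ \ 1\leq i\leq\ell.
\end{equation}
In particular $\sigma(k,\ell)\geq1/(J\ell)$.
\end{thm}

Our first result shows that the predicted exponent is wrong for every $k,\ell\geq2$.

\begin{thm}\label{Counter}
Let $\ell\geq2$ and $M=\max\{\ell+1,2\ell-3\}$. For every $N\in\N$ there exist $P_1,\dots,P_\ell\in\R[n]$, of degree at most $2$ and vanishing at $0$, such that
\[\max_{1\leq i\leq\ell}\|P_i(n)\|\geq c_\ell\, N^{-1/M}\quad\text{for all}\quad1\leq n\leq N,\]
where $c_\ell>0$ depends only on $\ell$. In particular $\sigma(k,\ell)\leq1/M<1/\ell$ for all $k\geq2$.
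\end{thm}

Most of the paper is devoted to the opposite inequality. Put
\[J_2=\tfrac{11}3,\qquad J_3=\tfrac{17}3,\qquad J_k=\min\{2^{k-1},\,k(k-1)\}\quad(k\geq4),\]
\[J_2^*=\tfrac72,\qquad J_k^*=\min\{2^{k-1},\,k(k-1),\,k(\log k+8.02113)\}\quad(k\geq3).\]

\begin{thm}\label{MainThm}
Theorem \ref{ML} holds with $J=J_k$. If $P_i(n)=\alpha_in^k$ for all $i$, then it holds with $J=J_k^*$. In particular
\[\sigma(k,\ell)\geq\frac1{J_k\ell}\qquad\text{and}\qquad\sigma^*(k,\ell)\geq\frac1{J_k^*\ell}.\]
\end{thm}

For $k=2,3,4$ this replaces the values $21$, $63$, $126$ in Theorem \ref{ML} by $11/3$, $17/3$, $8$. For monomials it lowers the order of $J$ from $k^2$ to $k\log k$. It improves on Schmidt's bound for squares as soon as $\ell\geq3$.

The numbers $1/J_k$ for $k\geq4$, and $1/J_k^*$ for $k\geq3$, are the exponents obtained for a \emph{single} polynomial in \cite{B82}, \cite{B16}, \cite{Hu} and \cite[Theorem 1.2]{BW1}. On the other hand
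\begin{equation}\label{single}
\ell\,\sigma(k,\ell)\leq\sigma(k,1)\qquad\text{and}\qquad\ell\,\sigma^*(k,\ell)\leq\sigma^*(k,1),
\end{equation}
because if $H\in\N$ and $\|H^iP(n)\|\leq1/(2H)$ for $0\leq i<\ell$, then $\|P(n)\|\leq H^{-\ell}$. So in these degrees any improvement of Theorem \ref{MainThm}, for even one value of $\ell$, would also improve those results.

When only one of the conditions is non-linear we can close the gap between the upper and lower bounds, in the following general form.

\begin{thm}\label{Diff}
Let $\eps>0$.
\begin{itemize}
\item[(i)] If $A\subseteq[1,N]$, $|A|\geq2$ and $\alpha\in\R$, then there exists a non-zero $n\in A-A$ with
\[\|\alpha n^2\|\leq C(\eps)\,N^{1/2+\eps}/|A|.\]
\item[(ii)] There are arbitrarily large $N$, sets $A\subseteq[1,N]$ with $|A|\geq N^{1/2}$, and $\alpha\in\R$, such that $\|\alpha n^2\|\geq N^{-\eps}$ for all non-zero $n\in A-A$.
\end{itemize}
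\end{thm}

The case $A=[1,N]$ of (i) is Heilbronn's theorem.

\begin{cor}\label{Bohr}
For systems $\alpha_1n^2,\alpha_2n,\dots,\alpha_\ell n$, the conclusion \eqref{volume} holds with $J=2$. No smaller value of $J$ is valid for all $\ell$.
\end{cor}

We do not determine $\sigma(k,\ell)$ exactly. For general quadratic systems, the least $J$ that is valid in \eqref{volume} for all $\ell$ is shown only to lie between $2$ and $11/3$. Our examples mix linear and quadratic terms, so they leave open the possibility that $\sigma^*(k,\ell)=1/\ell$.

\subsection{An outline of the paper}
Theorem \ref{Counter} is proved in Section \ref{countersec}. The point is that linear conditions can turn $\beta n^2$ into a positive definite form. Positivity is used in a related way by Pohoata \cite{P}, who works with the trace form of a totally real field in a problem about points and lines.

Theorem \ref{MainThm} is proved in Section \ref{mainsec}. The framework is that of \cite[Appendix B]{LM}, which comes from \cite{S} and \cite{GT}: average a kernel along the orbit, separate the structured frequencies from the uniform ones, and descend to a lattice of lower rank. As in \cite[Section 3]{LM}, we also count solutions of an additive equation in many variables, and select a good scale from an increasing sequence of scales.

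Two further ideas are due to Maynard \cite{M}. One is to descend along many frequencies at once. The other is to force these frequencies to share a denominator, by extracting a common factor and adding fractions with nearly coprime denominators. Lau \cite{Lau} carried this out for vectors of fractions. Their arguments keep only the square root of the number of frequencies, and lose more in the descent. What is new here is that Lemmas \ref{Common} and \ref{Descent} lose nothing in the exponent.

Theorem \ref{Diff} and Corollary \ref{Bohr} are proved in Section \ref{diffsec}, by combining Heilbronn's argument with a simple case of the double large sieve \cite{BI}. The estimates for Weyl sums that we quote are stated in Appendix \ref{weylsec}.

\subsection{Notational convention}
We write $e(x)=e^{2\pi ix}$, and $[1,N]$ for $\{1,\dots,N\}$. The letter $\tau$ denotes the divisor function. Implied constants, and the positive constant $c$, may depend on $k$, $\ell$, $\eps$, the dimension, and any other parameter described as fixed. They never depend on $N$, on a lattice, or on the coefficients of a polynomial.

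\section{The proof of Theorem \ref{Counter}}\label{countersec}

We use two constructions. The first rests on positivity over $\R$, and the second on a binary form that is anisotropic modulo a prime.

\begin{lem}\label{real}
Let $r,H\in\N$, let $q_1,\dots,q_r$ be distinct primes in $[H^2/2,H^2]$, and put
\[q=q_1\cdots q_r,\qquad\beta=\frac1{q_1}+\cdots+\frac1{q_r}+\frac1{(qH)^2}.\]
If $0<|n|\leq qH/2$ and $\|n/q_i\|\leq1/(2\sqrt r\,H)$ for all $i$, then $\|\beta n^2\|\geq H^{-2}$.
\end{lem}

\begin{lem}\label{padic}
Let $p\equiv3\pmod4$ be prime and $q=p^2+1$. Choose $\bar p\in\Z$ with $p\bar p\equiv1\pmod{q^3}$, and put $\beta=\bar p\,(q^2+1)/q^3$. Then
\[\max\{\|n/q\|,\|\beta n^2\|\}>\frac1{4p}\quad\text{for all}\quad1\leq n\leq p^3/2.\]
\end{lem}

\subsection{Proof of Theorem \ref{Counter}}
We may assume that $N$ is large. Suppose first that $\ell\geq3$, and apply Lemma \ref{real} with $r=\ell-2$ to the $\ell$ polynomials
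\[n/q_1,\ \dots,\ n/q_r,\quad\beta n^2,\quad H\beta n^2.\]
Assume that for some $1\leq n\leq qH/2$ all of them are within $1/(2\sqrt r\,H)$ of an integer. Then $H^{-2}\leq\|\beta n^2\|\leq1/(2H)$, so $\|H\beta n^2\|=H\|\beta n^2\|\geq1/H$, a contradiction. Since $qH\gg H^{2\ell-3}$, we can choose $H\ll N^{1/(2\ell-3)}$ with $qH/2\geq N$. This gives the exponent $1/(2\ell-3)$.

Now let $\ell\geq2$. With $p,q,\beta$ as in Lemma \ref{padic} and $g=p^{\ell-2}$, consider the $\ell$ polynomials
\[n/(gq),\quad\beta(n/g)^2,\quad n/p^j\ \ (1\leq j\leq\ell-2).\]
Assume that all of them are within $1/(4p)$ of an integer. The last $\ell-2$ conditions show successively that $p,p^2,\dots,g$ divide $n$. Lemma \ref{padic}, applied to $n/g$, then gives $n>p^{\ell+1}/2$. Choosing $p\ll N^{1/(\ell+1)}$ with $p^{\ell+1}/2\geq N$ gives the exponent $1/(\ell+1)$.\qed

\subsection{Proof of Lemmas \ref{real} and \ref{padic}}

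\begin{proof}[Proof of Lemma \ref{real}]
Let $x_i$ be a residue of $n$ modulo $q_i$ of least absolute value. Then $\beta n^2$ is congruent modulo $1$ to
\[t=\frac{x_1^2}{q_1}+\cdots+\frac{x_r^2}{q_r}+\frac{n^2}{(qH)^2}.\]
We have $x_i^2/q_i=q_i\|n/q_i\|^2\leq1/(4r)$, and the last term is at most $1/4$. So $0\leq t\leq1/2$ and $\|\beta n^2\|=t$. If some $x_i\neq0$, then $t\geq1/q_i\geq H^{-2}$. Otherwise $q$ divides $n$, and the last term is at least $H^{-2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{padic}]
Suppose that both quantities are at most $1/(4p)$. Then $n\equiv x\pmod q$ for some $x$ with $|x|\leq q/(4p)\leq p/2$. Put $u=q^2x^2+n^2$, so that
\[u\equiv(q^2+1)n^2\pmod{q^3}\qquad\text{and}\qquad0<u\leq\frac{q^4}{16p^2}+\frac{p^6}4<\frac{q^3}2.\]
The bound on $\|\beta n^2\|$ says that $\bar pu\equiv v\pmod{q^3}$ for some $v$ with $|v|\leq q^3/(4p)$. Hence $u\equiv pv\pmod{q^3}$, and comparing sizes gives $u=pv$.

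As $q\equiv1\pmod p$, it follows that $p$ divides $x^2+n^2$, and therefore divides both $x$ and $n$. Thus $x=0$, so $pq$ divides $n$. This contradicts $n\leq p^3/2$.
\end{proof}

\section{The proof of Theorem \ref{MainThm}}\label{mainsec}

Fix $k\geq2$. We put $K=\{1,\dots,k\}$ in the \emph{general case} and $K=\{k\}$ in the \emph{monomial case}, and treat the two cases together.

\subsection{Lattices, Weyl sums and a reformulation}
\subsubsection{Lattices}
Let $\La$ be a full rank lattice in a Euclidean space $E$ of dimension $d$, and let $\La^*$ be its dual. We allow $d=0$, in which case $\det\La=1$. Call $\La$ \emph{separated} if $|m|\geq1$ for all non-zero $m\in\La$. For a separated lattice and fixed $u>0$,
\begin{equation}\label{count}
\det\La\gg1\qquad\text{and}\qquad|\{\xi\in\La^*:|\xi|\leq u\}|\ll\det\La.
\end{equation}
Both bounds follow from the theta identity
\[\sum_{\xi\in\La^*}e^{-\pi|\xi|^2}=\det\La\sum_{m\in\La}e^{-\pi|m|^2},\]
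in which the last sum is $O(1)$.

For our kernel it is convenient to replace the Gaussian by a function of bounded spectrum. Fix a non-zero, real, even Schwartz function $\psi$ on $\R^d$ whose Fourier transform is supported in $|\xi|\leq1/2$. Put $\phi(x)=(\rho^2-|x|^2)\psi(x)^2$, with $\rho=\rho(d)\geq1$ so large that $\widehat\phi(0)>0$. Then $\widehat\phi$ is supported in the unit ball, and by Poisson summation
\begin{equation}\label{kernel}
\sum_{\xi\in\La^*}\widehat\phi(\xi)e(\xi\cdot x)=\det\La\sum_{m\in\La}\phi(x+m)\leq0\quad\text{whenever}\quad\dist(x,\La)\geq\rho.
\end{equation}

\subsubsection{Weyl sums}
Suppose that for each $N$ we are given a non-empty set $\mathcal N\subseteq[1,N]$. For $\theta\in\R^K$ put
\[S(\theta)=\frac1{|\mathcal N|}\sum_{n\in\mathcal N}e\Bigl(\sum_{j\in K}\theta_jn^j\Bigr).\]
Call a pair of numbers $\kappa,W\geq1$ \emph{admissible} if the sets $\mathcal N$ can be chosen so that the following holds for every $\eta>0$ and all sufficiently large $N$. Whenever $|S(\theta)|\geq1/T$ with $1\leq T\leq N^{1/W-\eta}$, there exists $q\in\N$ with
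\begin{equation}\label{inverse}
q\leq N^\eta T^\kappa\qquad\text{and}\qquad\|q\theta_j\|\leq N^{\eta-j}T^\kappa\quad(j\in K).
\end{equation}
In the general case we require that $\mathcal N=[1,N]$ and $\kappa=k$.

Fix an admissible pair. Put $(a,b)=(3,3)$ in the general case and $(a,b)=(2,k)$ in the monomial case, and set
\begin{equation}\label{J}
J=\max\Bigl\{W,\ \kappa,\ \frac{2a\kappa-1}b\Bigr\}.
\end{equation}

\subsubsection{A reformulation}

\begin{propn}\label{lattice}
For each $d\geq0$ there is a constant $C_d\geq1$ with the following property. Let $\eps>0$, let $\La$ be a separated lattice in a $d$-dimensional space $E$, and let $P(n)=\sum_{j\in K}n^j\alpha_j$ with $\alpha_j\in E$. Then there exists $n\in\N$ with
\[n\ll(\det\La)^{J+\eps}\qquad\text{and}\qquad\dist(P(n),\La)\leq C_d.\]
\end{propn}

\begin{proof}[Proof that Proposition \ref{lattice} implies Theorem \ref{MainThm}]
Taking $\La=\prod_i(C_\ell/\delta_i)\Z$ and $P=(C_\ell P_i/\delta_i)_i$ gives \eqref{volume}, with $J$ as in \eqref{J}.

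By Appendix \ref{weylsec}, the pair $\kappa=k$, $W=\min\{2^{k-1},k(k-1)\}$ is admissible in both cases. In the general case it gives $J=\max\{W,2k-\frac13\}=J_k$. In the monomial case it gives $J=\max\{W,4-\frac1k\}$, which is $7/2$ for $k=2$ and $W$ for $k\geq3$.

For monomials with $k\geq6$, the pair $\kappa=2k$, $W=k(\log k+8.02113)$ is also admissible, and gives $J=W$. The better of the two choices is $J_k^*$.
\end{proof}

\subsection{Decomposition}
We prove Proposition \ref{lattice} by induction on $d$, the case $d=0$ being trivial. Put $C_d=\max\{\rho,C_{d-1}+C_*\}$, where $C_*$ is the constant in Lemma \ref{Descent} below.

Suppose that the proposition fails for some $\eps>0$. Then there is a sequence of triples $(\La,P,N)$, with $N\to\infty$, such that
\begin{equation}\label{hole}
V:=\max\{1,\det\La\}\leq N^{1/(J+\eps)}\qquad\text{and}\qquad\dist(P(n),\La)>C_d\quad(1\leq n\leq N).
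\end{equation}
We write $X\lessapprox Y$ if $X\leq N^{o(1)}Y$ along this sequence. We assume that $N$ is large, and pass to subsequences when necessary. For $\xi\in\La^*$ put $\theta_j(\xi)=\xi\cdot\alpha_j$.

The first lemma discards the uniform frequencies.

\begin{lem}[Schmidt's alternative]\label{Schmidt}
Assume \eqref{hole}. There exist $Q,R\geq1$ and a non-empty set $B\subseteq\La^*\setminus\{0\}$, contained in the unit ball, such that $QR\lessapprox|B|^\kappa$ and the following holds. For each $\xi\in B$ there is a point $y(\xi)\in(\Q/\Z)^K$, of order $q(\xi)\leq Q$, with
\[\|\theta_j(\xi)-y_j(\xi)\|\leq R/N^j\qquad(j\in K).\]
In the general case, $(y_2(\xi),\dots,y_k(\xi))$ also has order $q(\xi)$.
\end{lem}

The second lemma makes all the denominators equal, and keeps the same exponent $\kappa$.

\begin{lem}[Common denominator]\label{Common}
Assume \eqref{hole}. There exist an integer $g\geq1$, a real number $L\geq g$ and a non-empty set $B'\subseteq\La^*\setminus\{0\}$ such that $L\lessapprox|B'|^\kappa$ and
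\begin{equation}\label{resonant}
|\xi|\leq2,\qquad\|g\,\theta_j(\xi)\|\leq L/N^j\qquad(\xi\in B',\ j\in K).
\end{equation}
\end{lem}

The third lemma converts the size of $B'$ into an equal saving in the determinant. It does not use \eqref{hole}.

\begin{lem}[Descent]\label{Descent}
There is a constant $C_*=C_*(k,d)$ with the following property. Let $\La$ be separated, let $g\in\N$ and $L\geq g$, and let $B'\subseteq\La^*\setminus\{0\}$ be a non-empty set satisfying \eqref{resonant} and
\begin{equation}\label{many}
|B'|\geq C_*L\det\La/N.
\end{equation}
Then there exist a real number $G\geq1$, an integer $1\leq q\leq LG$, a separated lattice $\La'$ in a proper subspace $E'$ of $E$, and a map $P'(n)=\sum_{j\in K}n^j\alpha_j'$ with $\alpha'_j\in E'$, such that
\[\det\La'\leq C_*\frac{\det\La}{G|B'|}\]
and
\[\dist(P(qn),\La)\leq\dist(P'(n),\La')+C_*\qquad(1\leq n\leq N/(LG)).\]
\end{lem}

\subsection{Proof of Proposition \ref{lattice}}
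Take $g$, $L$ and $B'$ from Lemma \ref{Common}. By \eqref{count} we have $|B'|\ll V$. Since $\kappa\leq J$,
\[LV/|B'|\lessapprox|B'|^{\kappa-1}V\ll V^\kappa\leq N^{1-c},\]
so \eqref{many} holds and Lemma \ref{Descent} applies.

The inductive hypothesis, with $\eps/2$ in place of $\eps$, gives an $n\in\N$ with
\[\dist(P'(n),\La')\leq C_{d-1}\qquad\text{and}\qquad n\ll\Bigl(\frac V{G|B'|}\Bigr)^{J+\eps/2}.\]
As $G\geq1$ and $J\geq\kappa\geq1$, we have
\[LGn\ll V^{J+\eps/2}L/|B'|^\kappa\lessapprox V^{J+\eps/2}\leq N^{1-c}.\]
Hence $qn\leq LGn\leq N$, and $\dist(P(qn),\La)\leq C_{d-1}+C_*$. This contradicts \eqref{hole}.\qed

\subsection{Proof of Lemmas \ref{Schmidt}, \ref{Common} and \ref{Descent}}

\begin{proof}[Proof of Lemma \ref{Schmidt}]
Average \eqref{kernel} over $x=P(n)$ with $n\in\mathcal N$. The term $\xi=0$ is a positive constant, so
\[\sum_{\xi\in\La^*,\ 0<|\xi|\leq1}|S(\theta(\xi))|\gg1.\]
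This sum has $O(V)$ terms, so those smaller than $c/V$ can be discarded. Splitting the rest dyadically, we find $1\leq T\ll V$ and a non-empty set of $\gtrapprox T$ frequencies with $|S(\theta(\xi))|\geq1/T$.

Since $J\geq W$, we may apply \eqref{inverse} with any small fixed $\eta$. For each of these frequencies we obtain integers $q\geq1$ and $u_j$ with $q\lessapprox T^\kappa$ and $|q\theta_j(\xi)-u_j|\lessapprox T^\kappa N^{-j}$. Put $y_j(\xi)=u_j/q$ and
\[R(\xi)=\max\bigl\{1,\ \max_{j\in K}N^j\|\theta_j(\xi)-y_j(\xi)\|\bigr\}.\]
The order $q(\xi)$ of $y(\xi)$ divides $q$, so $q(\xi)R(\xi)\lessapprox T^\kappa$. Restricting $q(\xi)$ and $R(\xi)$ to popular dyadic ranges, we obtain $B$, $Q$ and $R$ with $QR\lessapprox T^\kappa\lessapprox|B|^\kappa$.

Now consider the general case. Write $y=y(\xi)$, and let $r$ be the order of $(y_2,\dots,y_k)$. The function $f(n)=e(y_1n+\cdots+y_kn^k)$ has period $q(\xi)$ and satisfies $f(n+r)=e(ry_1)f(n)$.

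If $r\neq q(\xi)$, then $e(ry_1)\neq1$. So $f$ sums to zero over a period, and its partial sums are at most $Q$ in absolute value. Partial summation then gives $|S(\theta(\xi))|\ll QR/N$, whence $N\ll TQR\lessapprox V^{k+1}$. This is impossible, because $J\geq2k-\frac13>k+1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Common}]
Take $B$, $Q$ and $R$ from Lemma \ref{Schmidt}. Note that $QR\lessapprox V^\kappa\leq N^{1-c}$.

\emph{Step 1: Removing a common factor.}
Put $\eta=(\log\log N)^{-1/4}$ and $B_g=\{\xi\in B:g\mid q(\xi)\}$. Choose $g\in\N$ to maximize $g^\eta|B_g|$. Then
\begin{equation}\label{maximal}
|B_g|\geq N^{-\eta}|B|\qquad\text{and}\qquad|B_{gt}|\leq t^{-\eta}|B_g|\quad(t\in\N).
\end{equation}
Put $x=Q/g$ and $w=gR$, so that $x,w\geq1$ and $xw\lessapprox|B_g|^\kappa$. For $\xi\in B_g$, the point $z(\xi)=gy(\xi)$ has order $r(\xi)=q(\xi)/g\leq x$, and
\begin{equation}\label{approx}
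\|g\,\theta_j(\xi)-z_j(\xi)\|\leq w/N^j\qquad(j\in K).
\end{equation}
In the general case $(z_2(\xi),\dots,z_k(\xi))$ also has order $r(\xi)$.

Suppose that some fibre of the map $z$ has $\nu>w^{1/\kappa}$ elements. Then $\nu\geq2$. Subtracting one element of this fibre from the others gives a set $B'$ of size at least $\nu/2$ that satisfies \eqref{resonant} with $L=2w$, and we are done. We therefore assume that
\begin{equation}\label{fibres}
\text{every fibre of $z$ has at most $w^{1/\kappa}$ elements.}
\end{equation}

Under this assumption we shall show that $x\lessapprox1$. This suffices. Indeed, let $r$ be the most popular value of $r(\xi)$, and let $B'$ be the set on which it is attained. Then \eqref{resonant} holds with $gr$ in place of $g$ and with $L=rw\lessapprox|B'|^\kappa$.

\emph{Step 2: A typical sum almost determines its summands.}
Fix $m\in\N$. Call $(\xi_1,\dots,\xi_m)\in B_g^m$ \emph{good} if the numbers $r_i=r(\xi_i)$ satisfy $\gcd(r_i,r_{i'})\leq N^\eta$ for all $i\neq i'$.

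By \eqref{maximal} and the divisor bound, for any given $\xi\in B_g$ the proportion of $\xi'\in B_g$ with $\gcd(r(\xi),r(\xi'))>N^\eta$ is at most
\[\sum_{t\mid r(\xi),\ t>N^\eta}t^{-\eta}\leq N^{O(\eta^4)-\eta^2}=o(1).\]
So at least half of all $m$-tuples are good. For a good tuple put
\[s=z(\xi_1)+\cdots+z(\xi_m)\qquad\text{and}\qquad D=\prod_{i<i'}\gcd(r_i,r_{i'})\leq N^{m^2\eta}.\]
We claim that
\begin{itemize}
\item[(a)] given $s$, there are $\lessapprox1$ possibilities for $(r_1,\dots,r_m)$, and in the general case the same is true given only $(s_2,\dots,s_k)$;
\item[(b)] given $s$ and $(r_1,\dots,r_m)$, there are $\lessapprox1$ possibilities for $(z(\xi_1),\dots,z(\xi_m))$.
\end{itemize}

For (a), let $t\leq N^m$ be the order of $s$. The integer $t\prod_{i'\neq i}r_{i'}$ annihilates $z(\xi_i)$, so it is divisible by $r_i$. Comparing the powers of each prime, we see that $r_i$ divides $tD$. There are $\lessapprox1$ choices for $D$, and then $\lessapprox1$ choices for each $r_i$ by the divisor bound. In the general case the same argument applies with the first coordinate deleted, since this does not change the orders $r_i$.

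For (b), two possible tuples differ by a tuple $(v_1,\dots,v_m)$ with $r_iv_i=0$ and $\sum_iv_i=0$. The order of $v_i$ divides both $r_i$ and $\prod_{i'\neq i}r_{i'}$, so it divides $D$. This leaves at most $D^{km}\lessapprox1$ possibilities.

\emph{Step 3: Counting.}
Put $X_m=x^mw$. In the general case assume that $X_m\leq N^{3/2}$. We claim that
\begin{equation}\label{key}
X_m^{1/\kappa}\lessapprox V\Bigl(1+\frac{X_m^a}{N^b}\Bigr).
\end{equation}
To see this we count good tuples. By \eqref{count} there are $O(V)$ choices for $\zeta=\xi_1+\cdots+\xi_m$. Once $\zeta$ is chosen, \eqref{approx} confines $s_j$ to within $mw/N^j$ of $g\,\theta_j(\zeta)$. Each $s_j$ has order at most $x^m$, and distinct points of such order are at least $x^{-2m}$ apart. So the number of choices for $s_j$ is
\[\ll1+x^{2m}w/N^j\leq1+X_m^2/N^j.\]
In the monomial case this gives $O(1+X_m^2/N^k)$ choices for $s$.

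In the general case it gives $O(1+X_m^2/N^2)$ choices for $(s_2,\dots,s_k)$, because $X_m^2\leq N^3$. By (a) there are then $\lessapprox1$ choices for the $r_i$. Since $s_1$ is a multiple of $1/(r_1\cdots r_m)$, there are then $O(1+X_m/N)$ choices for $s_1$.

In both cases, therefore, there are $\lessapprox1+X_m^a/N^b$ choices for $s$. By (a) and (b) there are then $\lessapprox1$ choices for the points $z(\xi_i)$. By \eqref{fibres} there are at most $w^{(m-1)/\kappa}$ choices for $\xi_1,\dots,\xi_{m-1}$, and these determine $\xi_m$ because $\zeta$ is known. Hence
\[(xw)^{m/\kappa}\lessapprox|B_g|^m\lessapprox V\Bigl(1+\frac{X_m^a}{N^b}\Bigr)w^{(m-1)/\kappa},\]
which is \eqref{key}.

\emph{Step 4: Choosing the scale.}
Put $Y=N^{1/(J+\eps/2)}$, so that $V\leq YN^{-c}$ and $Y^J\leq N^{1-c}$. Since $X_1=QR\lessapprox V^\kappa$, we have $x\leq X_1\leq Y^\kappa$.

Suppose that $x\geq N^\delta$ along a subsequence, for some fixed $\delta>0$. Let $m$ be the least integer with $X_m>Y^\kappa$. This $m$ is bounded, so we may take it to be fixed. We have $m\geq2$ and
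\[Y^\kappa<X_m=xX_{m-1}\leq Y^{2\kappa}.\]
In the general case $Y^{2k}\leq N^{3/2}$, because $J\geq2k-\frac13\geq4k/3$. So \eqref{key} applies in both cases. Dividing it by $X_m^{1/\kappa}$, and using $V\leq Y$ and $2a\kappa-1\leq bJ$, we obtain
\[1\lessapprox\frac VY+\frac{Y^{2a\kappa-1}}{N^b}\ll N^{-c}.\]
This contradiction shows that $x\lessapprox1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Descent}]
Let $F$ be the real span of $B'$, and let $r\geq1$ be its dimension. Let $\Gamma$ be the lattice generated by $B'$, and let $I$ be its index in $\Gamma_0=\La^*\cap F$. Put $E'=F^\perp$ and $\La'=\La\cap E'$.

We use two standard facts. The orthogonal projection of $\La$ onto $F$ is the dual lattice of $\Gamma_0$. Also, $\La'$ has full rank in $E'$, with
\begin{equation}\label{det}
\det\La'=\det\La\det\Gamma_0=\det\La\det\Gamma/I.
\end{equation}
Since $\La'$ is separated, \eqref{count} and \eqref{det} give $\det\Gamma\geq\det\Gamma_0\gg1/\det\La$.

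Choose $\xi_1,\dots,\xi_r\in B'$ to maximize the volume $v=|\xi_1\wedge\cdots\wedge\xi_r|$, and note that $0<v\leq2^r$. By Cramer's rule, every $\xi\in B'$ has the form $\sum_ic_i\xi_i$ with all $|c_i|\leq1$. So each element of the finite group
\[\mathcal G=\Gamma/(\Z\xi_1+\cdots+\Z\xi_r)\]
is represented by at most $3^r$ points of $B'$. Moreover $|\mathcal G|=v/\det\Gamma\ll\det\La$.

Put $G=2^rI/v\geq I$ and $q=gI\leq LG$. Since $|B'|\leq3^rv/\det\Gamma$, it follows from \eqref{det} that
\[\det\La'\leq6^r\frac{\det\La}{G|B'|}.\]

Next we show that the approximations in \eqref{resonant} are consistent with one another. Fix $j\in K$. Choose $\omega_j\in F$ so that
\[\xi_i\cdot\omega_j\equiv g\,\theta_j(\xi_i)\pmod1\qquad\text{and}\qquad|\xi_i\cdot\omega_j|\leq L/N^j\qquad(1\leq i\leq r).\]
The basis of $F$ dual to $\xi_1,\dots,\xi_r$ consists of vectors of length at most $2^{r-1}/v$, so
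\begin{equation}\label{omega}
|\omega_j|\ll L/(vN^j).
\end{equation}
Put $\gamma_j=g\alpha_j-\omega_j$. Then $\chi(\xi)=\xi\cdot\gamma_j$ defines a homomorphism $\chi:\mathcal G\to\R/\Z$. For $\xi=\sum_ic_i\xi_i\in B'$ we have
\[\|\chi(\xi)\|\leq\|g\,\theta_j(\xi)\|+\sum_i|c_i||\xi_i\cdot\omega_j|\leq\delta,\qquad\text{where}\quad\delta=(r+1)L/N.\]

Suppose that $\chi(\xi)\neq0$ for some $\xi\in B'$. Then the image of $\chi$ is a cyclic group of order $t\geq1/\delta$. The proportion of $\mathcal G$ on which $\|\chi\|\leq\delta$ is therefore at most $(2\delta t+1)/t\leq3\delta$. It follows that
\[|B'|\leq3^{r+1}\delta|\mathcal G|\ll L\det\La/N,\]
which contradicts \eqref{many} if $C_*$ is large. So $\chi$ vanishes on $B'$, and hence on $\Gamma$.

Since $I\Gamma_0\subseteq\Gamma$, we have $\xi\cdot I\gamma_j\in\Z$ for all $\xi\in\Gamma_0$. We may therefore write $I\gamma_j=\lambda_j+\beta_j$ with $\lambda_j\in\La$ and $\beta_j\in E'$. Thus $q\alpha_j=\lambda_j+\beta_j+I\omega_j$. Taking $\alpha_j'=q^{j-1}\beta_j$, we obtain
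\[P(qn)\equiv P'(n)+\sum_{j\in K}(qn)^{j-1}nI\omega_j\pmod\La.\]
If $n\leq N/(LG)$, then $qn\leq N$. By \eqref{omega} the last sum then has length $\ll nIL/(vN)\leq1$. As $\La'\subseteq\La$, the lemma follows.
\end{proof}

\section{The proof of Theorem \ref{Diff}}\label{diffsec}

\subsection{Proof of part (i)}
Put $H=\lfloor|A|N^{-1/2-\eps}\rfloor$. We may assume that $N$ is large and that $H\geq1$. With $\rho=\rho(1)$ as in \eqref{kernel}, suppose for a contradiction that $\|\alpha n^2\|\geq\rho/H$ for all non-zero $n\in A-A$.

Apply \eqref{kernel} to the lattice $H\Z$ at the points $H\alpha(x-y)^2$, and sum over $x,y\in A$. The terms with $x=y$ contribute $O(H|A|)=o(|A|^2)$, so
\[\sum_{h=1}^H|\Sigma_h|\gg|A|^2,\qquad\text{where}\quad\Sigma_h=\sum_{x,y\in A}e(h\alpha(x-y)^2).\]
Fix a Schwartz function $\Phi\geq0$ with $\Phi\geq1$ on $[0,1]$ and with $\widehat\Phi$ supported in $[-1,1]$. By the Cauchy-Schwarz inequality and Poisson summation,
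\[|\Sigma_h|^2\leq|A|\sum_{y\in\Z}\Phi(y/N)\Bigl|\sum_{x\in A}e(h\alpha x^2-2h\alpha xy)\Bigr|^2\ll|A|NR_h,\]
where $R_h$ counts the pairs $(x,x')\in A^2$ with $\|2h\alpha(x-x')\|\leq1/N$. Hence
\[\sum_{h=1}^HR_h\gg\frac{|A|^3}{HN}\geq|A|HN^{2\eps}.\]
The pairs with $x=x'$ contribute only $|A|H$. So for some $x'\in A$ there are $\gg HN^{2\eps}$ pairs $(h,u)$ with
\begin{equation}\label{pairs}
1\leq h\leq H,\qquad0\neq u\in A-x',\qquad\|2hu\alpha\|\leq1/N.
\end{equation}

By Dirichlet's theorem we may write $\alpha=a/q+\beta$, with $\gcd(a,q)=1$, $1\leq q\leq8HN$ and $|\beta|\leq1/(8qHN)$. Each product $y=2hu$ arising in \eqref{pairs} satisfies
\[|y|\leq2HN,\qquad|y\beta|\leq\frac1{4q},\qquad\Bigl\|\frac{ya}q\Bigr\|\leq\frac1N+\frac1{4q}.\]
The number of such integers $y$ is $O((1+q/N)(1+HN/q))$, which is $O(H)$ if $q\geq N/2$. By the divisor bound, however, the pairs \eqref{pairs} give $\gg HN^\eps$ distinct products. So $q<N/2$. It follows that $\|ya/q\|<1/q$, and hence every pair in \eqref{pairs} satisfies
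\[q\mid2hu\qquad\text{and}\qquad|2hu\beta|\leq1/N.\]

Now $\sum_{h\leq H}\gcd(q,2h)/h\ll\tau(q)\log N$. So some $h$ occurs in \eqref{pairs} with at least $4gH/h$ values of $u$, where $g=\gcd(q,2h)$. These values are multiples of $q/g$, so at least $4H/h$ of them lie in one residue class modulo $q$.

Let $U$ be the largest of their absolute values. Then $U\leq N$ and $|\beta|U\leq1/(2hN)$. Two of them differ by a multiple $n$ of $q$ with
\[0<n\leq\frac{2U}{4H/h-1}\leq\frac{Uh}H.\]
This $n$ lies in $A-A$, and
\[\|\alpha n^2\|\leq|\beta|n^2\leq\frac h{2H^2}<\frac1H,\]
a contradiction.\qed

\subsection{Proof of part (ii) and of Corollary \ref{Bohr}}
Fix $r$, let $H$ be large, and take $q_i$, $q$ and $\beta$ as in Lemma \ref{real}. Put $N=\lfloor qH/2\rfloor$, so that $N\asymp H^{2r+1}$.

By the pigeonhole principle there is a set $A\subseteq[1,N]$ with $|A|\gg NH^{-r}\gg N^{1/2}H^{1/2}$ such that $\|n/q_i\|\leq1/(2\sqrt r\,H)$ for all $n\in A-A$ and all $i$. By Lemma \ref{real}, $\|\beta n^2\|\geq H^{-2}$ for all non-zero $n\in A-A$. Taking $r>1/\eps$ proves (ii).

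For the corollary, the pigeonhole principle gives a set $A\subseteq[1,N]$ with $|A|\gg\delta_2\cdots\delta_\ell N$ such that $\|\alpha_in\|\leq\delta_i$ for all $n\in A-A$ and $2\leq i\leq\ell$. If $N^{1/2-\eps}$ exceeds a large constant times $(\delta_1\cdots\delta_\ell)^{-1}$, then (i) provides a positive $n\in A-A$ with $\|\alpha_1n^2\|\leq\delta_1$. This gives \eqref{volume} with $J=2$.

Conversely, Lemma \ref{real} gives such a system with $\ell=r+1$ and $\delta_1\cdots\delta_\ell\asymp H^{-r-2}$, whose least solution is $\gg H^{2r+1}$. So any valid $J$ is at least $(2r+1)/(r+2)$, which tends to $2$.\qed

\appendix
\section{Estimates for Weyl sums}\label{weylsec}

The following theorem says that the pair $\kappa=k$, $W=\min\{2^{k-1},k(k-1)\}$ is admissible, with $\mathcal N=[1,N]$.

\begin{thm}[Baker \cite{B82}, \cite{B16}, Hu \cite{Hu}]
Let $k\geq2$, $W=\min\{2^{k-1},k(k-1)\}$ and $\eta>0$, and let $N$ be sufficiently large. If $1\leq T\leq N^{1/W-\eta}$ and
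\[\Bigl|\sum_{n=1}^Ne(\theta_1n+\cdots+\theta_kn^k)\Bigr|\geq N/T,\]
then there is a positive integer $q\leq N^\eta T^k$ with $\|q\theta_j\|\leq N^{\eta-j}T^k$ for $1\leq j\leq k$.
\end{thm}

With $W=2^{k-1}$ this is \cite[Theorem 3]{B82}. With $W=2k(k-1)$, and for monomials with $W=k(k-1)$, it is \cite[Theorem 4]{B16}. For general polynomials with $W=k(k-1)$ it is Theorem 1.3 of the preprint \cite{Hu}. That preprint is needed only for the value of $J_k$ when $k\geq6$. Without it, the proof of Theorem \ref{MainThm} gives $\min\{2^{k-1},2k(k-1)\}$ in those degrees.

For monomials of large degree we restrict to smooth numbers.

\begin{thm}[Br\"udern and Wooley \cite{BW1}, \cite{BW2}]
Let $k\geq6$ and $W=k(\log k+8.02113)$. There exists $\eta_0=\eta_0(k)>0$ with the following property. Let $\mathcal N$ be the set of $n\in[1,N]$ with no prime factor above $N^{\eta_0}$, and put $f(\theta)=\sum_{n\in\mathcal N}e(\theta n^k)$.
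\begin{itemize}
\item[(i)] We have $f(\theta)\ll N^{1-1/W}$, unless there are coprime integers $a,q$ with $1\leq q\leq N$ and $|q\theta-a|\leq N^{1-k}$.
\item[(ii)] If such $a,q$ exist, then for every fixed $\eta>0$,
\[f(\theta)\ll N^{1+\eta}\bigl(q+N^k|q\theta-a|\bigr)^{-1/(2k)}+N^{9/10}.\]
\end{itemize}
\end{thm}

Part (i) is \cite[Theorem 1.1]{BW1}, and part (ii) is a weak form of the pointwise major arc estimate of \cite{BW2}.

Here $|\mathcal N|\gg N$ and $W>10$. So if $|f(\theta)|\geq|\mathcal N|/T$ with $T\leq N^{1/W-\eta}$ and $N$ large, then (i) supplies $a$ and $q$, and (ii) gives $q+N^k|q\theta-a|\leq N^\eta T^{2k}$. Thus the pair $\kappa=2k$, $W=k(\log k+8.02113)$ is admissible in the monomial case.

\begin{thebibliography}{99}

\bibitem{B82} R. C. Baker, \emph{Weyl sums and Diophantine approximation}, J. London Math. Soc. (2) 25 (1982), 25--34; correction, ibid. 46 (1992), 202--204.

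\bibitem{B86} R. C. Baker, \emph{Diophantine Inequalities}, Oxford University Press, 1986.

\bibitem{B16} R. C. Baker, \emph{Small fractional parts of polynomials}, Funct. Approx. Comment. Math. 55 (2016), 131--137.

\bibitem{BH} R. C. Baker and G. Harman, \emph{Small fractional parts of polynomials}, in Topics in Classical Number Theory (Budapest, 1981), North-Holland, 1984.

\bibitem{BI} E. Bombieri and H. Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 13 (1986), 449--472.

\bibitem{BW1} J. Br\"udern and T. D. Wooley, \emph{Estimates for smooth Weyl sums on minor arcs}, arXiv:2408.06441.

\bibitem{BW2} J. Br\"udern and T. D. Wooley, \emph{Estimates for smooth Weyl sums on major arcs}, arXiv:2405.18608.

\bibitem{GT} B. Green and T. Tao, \emph{New bounds for Szemer\'edi's theorem, II: A new bound for $r_4(N)$}, in Analytic Number Theory, Cambridge University Press, 2009, 180--204.

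\bibitem{H} H. Heilbronn, \emph{On the distribution of the sequence $n^2\theta$ (mod $1$)}, Quart. J. Math. 19 (1948), 249--256.

\bibitem{Hu} X. Hu, \emph{Improved Weyl bounds on short intervals}, arXiv:2609.02478.

\bibitem{Lau} C. F. Lau, \emph{Simultaneously small fractional parts of polynomials}, arXiv:2407.01611.

\bibitem{LM} N. Lyall and \'A. Magyar, \emph{Simultaneous polynomial recurrence}, Bull. Lond. Math. Soc. 43 (2011), 765--785.

\bibitem{M} J. Maynard, \emph{Simultaneous small fractional parts of polynomials}, Geom. Funct. Anal. 31 (2021), 150--179.

\bibitem{P} C. Pohoata, \emph{The sharp exponent for the minimal distance problem}, arXiv:2607.20422.

\bibitem{S} W. M. Schmidt, \emph{Small Fractional Parts of Polynomials}, CBMS Regional Conference Series in Mathematics 32, American Mathematical Society, 1977.

\bibitem{Z} A. Zaharescu, \emph{Small values of $n^2\alpha$ (mod $1$)}, Invent. Math. 121 (1995), 379--388.

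\end{thebibliography}

\end{document}
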